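# The Morava K-theory of iterated loop spaces of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime. For every height $h$ and every $n$, we prove that $K(h)_*\Omega^nS^{2m+1}$ has finitely many exterior generators, and we give their number in closed form. This determines the exact growth exponent of the Morava K-theory of the unordered configuration spaces of $\mathbb R^n$. For $h\le 2p-2$ we compute $K(h)_*\Omega^nS^k$ additively, in every Snaith weight, from explicit finite complexes built from the finite subgroups of a Lubin–Tate group.

## 1. Results

Fix an odd prime $p$ and a height $h\ge1$. For $k>n$, the Snaith splitting identifies $\Sigma^\infty_+\Omega^nS^k$ with the free $\mathbb E_n$-algebra on $S^{k-n}$. So $K(h)_*\Omega^nS^k$ is graded by weight.

This free algebra is a higher enveloping algebra of a spectral Lie algebra. The description of such algebras by Knudsen and by Antolín Camarena–Brantner–Heuts gives a spectral sequence for its homology [ABH, Theorem 1.8, Remark 1.9]. To my knowledge, $K(h)_*\Omega^nS^k$ has previously been computed, for $n\geq 2$, only in these cases:

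* $n=2$, by Yamaguchi [Ya], and $n=3,4$, by Tamaki [Ta];
* $h=1$, by Langsetmo [La];
* weight $p$, by Brantner–Hahn–Knudsen [BHK], using that spectral sequence.

Ravenel [Ra] proposed a conjectural program for the general case, which is listed as an open problem in [Kn].

The *series* of a vector space graded by weight and parity is $\sum_w(\dim_w^{\rm even}+\epsilon\dim_w^{\rm odd})t^w$, where $\epsilon^2=1$. Put

$$L(n)=\sum_{0\le i\le (n-1)/2}\binom{n+h-2-2i}{h-1}.$$

**Theorem A.** *Let $3\le n\le 2m$. Then $K(h)_*\Omega^nS^{2m+1}$ is the tensor product of an even algebra and an exterior algebra on finitely many odd generators. Its series is independent of $m$ and has the form*

$$\Pi_n(t)=\Pi_n^0(t)\prod_{j\ge1}\left(\frac{1+\epsilon t^{p^j}}{1-t^{p^j}}\right)^{\ell_j-\ell_{j-1}},\qquad \ell_0\le\ell_1\le\cdots .$$

*Here $(\Pi_n^0,\ell_0)$ is $(\frac1{1-t},1)$ for $n$ odd and $(1+\epsilon t,0)$ for $n$ even. For all large $j$,*

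$$\ell_j=L(n).$$

*For $3\le n<2m$, the series of $K(h)_*\Omega^nS^{2m}$ is $\Pi_{n-1}(t)\Pi_n(t^2)$.*

The series $\Pi_2$ is Yamaguchi's. It has the same form, with $\ell_j=\min(j,h)$.

To describe the individual $\ell_j$, let $Y$ be the Lubin–Tate formal group over $\mathbb Z_p$ with $[p](x)=px+x^{p^h}$. For $0\le a_0<\dots<a_s$, consider the finite set of flags $H_0\subset\dots\subset H_s$ of subgroups of $Y(\overline{\mathbb Q}_p)$ with $|H_i|=p^{a_i}$. Let $\mathcal F(a_0,\dots,a_s)$ be the $\mathbb Z_p$-algebra of functions on this set generated by the coefficients of the polynomials $\prod_{y\in H_i}(X-y)$. Put $c(H)=\prod_{0\ne y\in H}y$. Define a complex of finite abelian groups by

$$\mathcal G_d(r)^s=\bigoplus_{0\le a_0<\dots<a_s=d}\ \frac{c(H_0)^r\,\mathcal F(a_0,\dots,a_s)}{c(H_0)^{r+1}\,\mathcal F(a_0,\dots,a_s)},$$

with differential $(\partial f)(H_0,\dots,H_{s+1})=\sum_{i=0}^{s}(-1)^if(H_0,\dots,\widehat{H_i},\dots,H_{s+1})$.

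**Theorem B.** *For $n\ge3$,*

$$\ell_j\ \le\sum_{2r+1-s=n}\operatorname{length}H^s\mathcal G_{j+1}(r).$$

*Equality holds if $\min(h,j)\le 2p-2$, and also for all sufficiently large $j$.*

Thus for $h\le 2p-2$ a finite algebraic calculation gives the groups in all weights. The calculation stops when $\ell_j$ reaches $L(n)$.

**Corollary C.** *Let $n\ge3$, and let $\mathrm{UConf}_w(\mathbb R^n)$ be the space of $w$ unordered points in $\mathbb R^n$. The generating function of $\dim K(h)_*\mathrm{UConf}_w(\mathbb R^n)$ is rational, and for some $C>0$,*

$$\dim K(h)_*\mathrm{UConf}_w(\mathbb R^n)\sim C\,w^{\nu-1},\qquad \nu=\begin{cases}L(n)&n\text{ odd},\\ \binom{n+h-1}{h}&n\text{ even}.\end{cases}$$

Theorem A and Corollary C hold at every odd prime and every height. I do not treat $p=2$, and I do not determine the multiplication in the even factor. For $h>2p-2$, finitely many $\ell_j$ are only bounded. No claim is made about Ravenel's conjecture in its original form.

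**Method.** We show that the Dieudonné module of the Morava K-theory of an iterated bar construction is a homology theory on commutative algebras. This makes the problem linear. The idea that Dieudonné modules turn fibrations into exact sequences goes back to Goerss–Lannes–Morel and Goerss [Go], and Bousfield proved related exactness results for the K-theory of loop spaces. The complexes $\mathcal G$ are twisted forms of the building complex of Ando–Hopkins–Strickland and Rezk [R3]. The compactness argument in §6 is borrowed from Taylor–Wiles patching.

## 2. Known results used

### 2.1 Isogenies

Let $G_0=Y\otimes\mathbb F_p$. Its Frobenius $\Phi$ satisfies $\Phi^h=[p]$. Let $A=\mathbb Z_p[[u_1,\dots,u_{h-1}]]$ be its deformation ring [LT], with maximal ideal $\mathfrak m$ and a fixed universal formal group law. A homomorphism of deformations is determined by its reduction ("rigidity").

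Let $\mathcal O_j$ classify isogenies of deformations $\phi:G'\to G$ lifting $\Phi^j$. Equivalently, it classifies subgroups of order $p^j$ in $G'$ [S1]. Source and target give maps $\alpha,\beta:A\to\mathcal O_j$.

* Via $\alpha$, the ring $\mathcal O_j$ is finite free, and it is étale after inverting $p$.
* By rigidity, $A\widehat\otimes A\to\mathcal O_j$ is onto.
* The map $\beta$ is finite. Indeed, $p^j\phi^{-1}$ makes $\mathcal O_j$ a quotient of $\mathcal O_{(h-1)j}$, with source and target exchanged.

Put $c_j=\phi'(0)$. It divides $p^j$ and is multiplicative under composition. It agrees with $c(\ker\phi)$ up to a unit, and from now on we normalise $c(H)$ to be this derivative.

Tensor products $\mathcal O_i\otimes\mathcal O_j$ are taken over $A$, using $\beta$ on the left and $\alpha$ on the right. A bar denotes base change along the map $A\to\mathbb Z_p$ classifying $Y$, in the source variable. Thus

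$$\mathcal F(a_0,\dots,a_s)=\bar{\mathcal O}_{a_0}\otimes\mathcal O_{a_1-a_0}\otimes\dots\otimes\mathcal O_{a_s-a_{s-1}}.$$

Multiplication by $c(H_s)$ is a chain map $\tau:\mathcal G_d(r)\to\mathcal G_d(r+1)$.

### 2.2 Commutative algebras

Let $E$ be the Morava E-theory of $G_0$, with $E_*=A[u^{\pm1}]$. All $E$-homology is completed. Let $K=E/\mathfrak m$, with its unique homotopy commutative product [S3]. We use $u$ to regard $K_*X$ as a $\mathbb Z/2$-graded $\mathbb F_p$-vector space. The Adams operations $\psi^\lambda$, for $\lambda\in\mathbb Z_p^\times$, act compatibly on $E$ and $K$. They fix $A$ and send $u$ to $\lambda u$.

Let $\mathcal A$ be the pointed $\infty$-category of weight-graded $K(h)$-local $\mathbb E_\infty$-rings $R$ such that $R(0)$ is the unit and each $K_*R(w)$ is finite-dimensional. Suspension in $\mathcal A$ is the bar construction $B$. Write $\mathrm{Sym}$ for the free algebra. Write $\mathrm{triv}(X)$ for the trivial square-zero extension by $X$ in weight 1.

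We use the following form of Koszul duality (see [AF] and [ABH, Corollary 1.12]).

**(K)** The weightwise dual of $B^n\mathrm{triv}(S^{-k})$ is the localised free $\mathbb E_n$-algebra on $S^{k-n}$. Its product is dual to the cogroup structure of the suspension.

Note that $E\otimes\mathrm{triv}(S^{-k})$ depends only on the parity of $k$.

Let $Q_aR$ be the degree $a$ indecomposables of $E_*R$. The next facts are due to Strickland and Rezk [S2, R1, R2]. See also [BR, §§2–3].

**(P1)** $Q_aR$ is naturally a module over the ring $\Delta_a=Q_a\mathrm{Sym}(S^a)$. Suppose $X$ lies in positive weights and $E_*X$ is finite free in each weight. Then $E_*\mathrm{Sym}X$ is a free graded commutative algebra of finite type, and $Q_a\mathrm{Sym}X=\Delta_a\otimes_AE_aX$. If $E_*X$ is even, the dual of the Hopf algebra $E_0\mathrm{Sym}X$ is also polynomial.

**(P2)** The suspension $\sigma:Q_aR\to Q_{a+1}BR$ is linear over a ring map $\Delta_a\to\Delta_{a+1}$. This ring map is injective, is bijective for $a$ even, and identifies $\Delta_a$ with the primitives of $E_{a+1}\mathrm{Sym}(S^{a+1})$. Moreover $\mathcal O_j=E^0B\Sigma_{p^j}/\text{transfers}$, and

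$$\Gamma:=\Delta_{-1}=\bigoplus_j\mathrm{Hom}_A(\mathcal O_j,A).$$

The dual is taken via $\alpha$, the $j$th summand has weight $p^j$, and the product is dual to composition of isogenies.

**(P3)** $\Gamma$ is Koszul. The trivial module $A$ has a Koszul resolution $\Gamma\otimes_AC_\bullet$ inside the bar resolution, with $C_i$ finite free and $C_i=0$ for $i>h$. The dual of $C_i$ is

$$C^i=\operatorname{coker}\Big(\bigoplus\mathcal O_1\otimes\dots\otimes\mathcal O_2\otimes\dots\otimes\mathcal O_1\to\mathcal O_1^{\otimes i}\Big).$$

Double suspension in weight $p^j$ is induced by the zero section of the reduced complex permutation representation. Its Euler class is a unit multiple of $c_j$. So (P2) and the Thom isomorphism identify, inside $\Gamma[1/p]$ and for all $r\in\mathbb Z$,

$$\Delta_{2r-1}=\Gamma^{(r)},\qquad\Delta_{2r}=\Gamma^{(r+1)},\qquad\text{where }\ \Gamma^{(r)}=\bigoplus_j\mathrm{Hom}_A(c_j^r\mathcal O_j,A).\tag{1}$$

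The $\psi^\lambda$ act trivially on these rings, because $[\lambda]$ preserves every subgroup.

### 2.3 Hopf algebras

Our Hopf algebras are bicommutative, weight-graded, connected and of finite type. A $\mathbb Z/2$-graded one over $\mathbb F_p$ splits naturally as $\mathcal H^{\rm ev}\otimes\Lambda(O)$, where $\mathcal H^{\rm ev}$ is even and $O$ is the space of odd primitives.

Let $w=p^jw_0$ with $p\nmid w_0$. Define $D_w\mathcal H$ to be the group of primitive Witt vectors $(x_0,\dots,x_j)\in W_{j+1}(\mathcal H^{\rm ev})$ with $x_i$ of weight $p^iw_0$. These functors form the Dieudonné module, and they are additive and exact [Sc, Go]. The simple even Hopf algebras are the $\mathbb F_p[x]/x^p$. Hence $\mathcal H^{\rm ev}$ has series

$$\prod_w\left(\frac{1-t^{pw}}{1-t^w}\right)^{\operatorname{length}D_w\mathcal H}.\tag{2}$$

## 3. A homology theory

For $R\in\mathcal A$ and $n\ge2$, the algebra $K_*B^nR$ is a bicommutative Hopf algebra. Put $\mathbb D^n_w(R)=D_wK_*B^nR$.

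**Proposition 3.1.** *A cofibre sequence $R'\to R\to R''$ in $\mathcal A$ gives an exact sequence*

$$\mathbb D^2R'\to\mathbb D^2R\to\mathbb D^2R''\to\mathbb D^3R'\to\mathbb D^3R\to\cdots.$$

*Proof.* By rotating the cofibre sequence, it suffices to prove exactness at $\mathbb D^2R$. Let $\mathcal N$ and $\mathcal M$ be the Hopf kernel and cokernel of $K_*B^2R'\to K_*B^2R$. We must show that $\mathcal M^{\rm ev}\to K_*B^2R''$ is injective.

The bar spectral sequence converging to $K_*B^2R''$ is a spectral sequence of bicommutative Hopf algebras, finite in each weight. Hopf algebras are free over their Hopf subalgebras, so its $E^2$-page is $\mathcal M\otimes\mathrm{Tor}^{\mathcal N}(\mathbb F_p,\mathbb F_p)$. We work with the dual spectral sequence, in which

$$E_2=\mathcal M^*\otimes\mathrm{Ext}_{\mathcal N}(\mathbb F_p,\mathbb F_p)$$

and $d_k$ raises filtration by $k$. We must show that $Z=(\mathcal M^*)^{\rm ev}$ survives.

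By Borel's structure theorem, the Ext algebra is exterior on odd classes of filtration 1, tensored with a polynomial algebra on even classes of filtrations 1 and 2. Since $p>2$, the Verschiebung vanishes on these generators. So the even part is the restricted enveloping algebra $U(P)$ of its primitives $P$. Moreover $P$ is a free module over $\mathbb F_p[F]$, where $Fx=x^p$.

We claim inductively that

$$E_k=Z\otimes U(P/P_k)\otimes\Lambda(O_k),$$

where $O_k$ lies in filtrations $\le1$ and the submodule $P_k$ is generated in filtrations $\le k$.

Assume this for some $k\ge2$. Then $d_k$ vanishes on $Z\otimes U(P/P_k)$. Otherwise, its value on an element of least weight not killed by it would be a nonzero odd primitive of filtration at least 2.

Next, $d_kO_k$ lies in $P/P_k$, in filtrations $k$ and $k+1$. The operator $F$ is injective on $P/P_k$ in filtrations $\ge k$, since elements of $P_k$ of filtration $>k$ lie in $FP_k$. Also $p^ak\ne p^b(k+1)$ for all $a,b$. Hence a homogeneous basis of $d_kO_k$ freely generates an $\mathbb F_p[F]$-submodule. It therefore generates a polynomial Hopf subalgebra, and so is a regular sequence in $U(P/P_k)$.

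Taking homology divides out this sequence and replaces $O_k$ by $O_k\cap\ker d_k$. This proves the claim, and $Z$ survives. ∎

**Lemma 3.2.** *Let $\mathcal H$ be an even Hopf algebra over $\mathbb Z_p$ such that $\mathcal H$ and its dual are polynomial. Let $P\subset Q$ be its primitives and indecomposables. Then $D_w(\mathcal H/p)\cong(Q/P)_{pw}$, naturally in $\mathcal H$.*

*Proof.* Write $pw=p^ew_0$ with $p\nmid w_0$. For any polynomial $\mathbb Z_p$-algebra $\mathcal H$, the map

$$W_e(\mathcal H/p)\to\mathcal H/p^e,\qquad (x_i)\mapsto\sum_{i<e}p^i\tilde x_i^{\,p^{e-i}}$$

is a natural isomorphism onto the kernel of the de Rham differential [IR, III.1]. Apply this to $\mathcal H$ and $\mathcal H\otimes\mathcal H$. It identifies $D_w(\mathcal H/p)$ with the primitives $z\in\mathcal H/p^e$ of weight $pw$ satisfying $dz=0$.

For primitive $z$ the form $dz$ is translation invariant. So it vanishes exactly when $z$ is decomposable. The primitives of $\mathcal H/p^e$ are $P/p^e$, because the dual algebra is polynomial. Therefore

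$$D_w(\mathcal H/p)\cong\ker(P/p^e\to Q/p^e)_{pw}\cong(Q/P)_{pw}[p^e].$$

Finally, $pw$ kills $(Q/P)_{pw}$. Indeed, let $x$ have weight $pw$ and coproduct $\sum x'\otimes x''$, and let $\chi$ be the antipode. Then $\sum\mathrm{wt}(x')\,x'\chi(x'')$ is primitive and equals $pw\cdot x$ modulo decomposables. ∎

## 4. The spectral sequence

Put $T_m=\mathrm{triv}(S^{-1-2m})$.

**Proposition 4.1.** *For each $m$ and $w$ there is a spectral sequence $E^k_{s,q}(T_m)$, defined for $s\ge0$ and $q-s\ge2$, with $d^k:E^k_{s,q}\to E^k_{s-k,q-k+1}$. It converges to $\mathbb D^{q-s}_w(T_m)$ for $q-s\ge3$. Moreover:*

1. *$E^2_{s,q}=0$ unless $q=2r+1$ and $w=p^j$. In that case it is the Pontryagin dual of $H^s\mathcal G_{j+1}(r)$, and it vanishes for $s>\min(h,j)$.*
2. *The even differentials vanish, and $(\lambda^a-1)d^{2a+1}=0$ for all $\lambda\in\mathbb Z_p^\times$.*
3. *There is a map of spectral sequences $E_{s,q+2}(T_{m+1})\to E_{s,q}(T_m)$ which on $E^2$ is dual to $\tau$.*

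*Proof. Construction.* Let $R_\bullet\to T_m$ be the monadic bar resolution. Each $R_s$ is $\mathrm{Sym}X_s$ with $X_s$ as in (P1). The spectrum $X_s$ is a sum indexed by chains of partitions, and the degeneracies are induced by inclusions of summands. So the skeletal filtration has cofibres

$$\mathrm{sk}_s/\mathrm{sk}_{s-1}=B^s\mathrm{Sym}X_s^{\rm nd}$$

in $\mathcal A$, where $X_s^{\rm nd}$ is the nondegenerate summand. This summand lies in weights $>s$, so the filtration is finite in each weight.

Proposition 3.1 now gives an exact couple. Its $E^1$-page is the normalised complex of $\mathbb D^q(R_\bullet)$. That $d^1$ is the alternating sum of the faces follows, by Yoneda, from the usual statement for the cosimplicial spaces $\mathrm{Map}(R_\bullet,-)$. Thus $E^2_{s,q}=H_s\mathbb D^q(R_\bullet)$.

We use this formula also on the edge $q-s=2$. The $d^1$-boundaries there are permanent cycles, since they lift to $\mathbb D^2(\mathrm{sk}_s)$ through the map $B(\mathrm{sk}_{s+1}/\mathrm{sk}_s)\to B^2\mathrm{sk}_s$.

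*(1)* Let $R=\mathrm{Sym}X$ be as in (P1), and let $q\ge2$. Divide $E_*B^qR=E_*\mathrm{Sym}\Sigma^qX$ by the ideal generated by odd elements, take degree 0, and base change to $\mathbb Z_p$. This gives a lift of $(K_*B^qR)^{\rm ev}$ which is natural in the algebra $R$ and satisfies the hypotheses of Lemma 3.2. By (P2), its primitives are the image of suspension.

For any integer $e$, put $M_e=\bar\Gamma^{(e+1)}/\bar\Gamma^{(e)}$. Multiplying by $u^e$ and using (1), we obtain

$$\begin{aligned}\mathbb D^q_w(R)&\cong\big(\mathbb Z_p\otimes_A\operatorname{coker}(\sigma:Q_{2e-1}B^{q-1}R\to Q_{2e}B^qR)\big)_{pw}\\ &\cong\big(M_e\otimes_{\Delta_{2e-q}}Q_{2e-q}R\big)_{pw}.\end{aligned}\tag{3}$$

The second isomorphism is induced by iterated suspension. So (3) is natural for all algebra maps between such $R$, including the face maps.

The simplicial algebra $E_*R_\bullet$ is a levelwise free graded commutative resolution of $E_*T_m$. The latter is exterior on one odd class, so it is itself free and has no higher André–Quillen homology. Hence $Q_aR_\bullet$ is a free $\Delta_a$-resolution of $Q_aT_m$ (compare [BR, §3]).

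For $a$ even, $Q_aT_m=0$. So $E^2_{*,q}=0$ for $q$ even. For $q=2r+1$, take $e=r-m$ in (3). This gives

$$E^2_{s,2r+1}=\mathrm{Tor}_s^{\Gamma^{(-m)}}(M_{r-m},A)_{pw}.\tag{4}$$

Compute this Tor with the normalised bar complex. It lies in weights $p^d$. By (1) and §2.1, its Pontryagin dual in weight $p^d$ is $\mathcal G_d(r)$ with all lattices multiplied by $c(H_s)^{-m}$. This is isomorphic to $\mathcal G_d(r)$.

The group (4) vanishes for $s>h$ by (P3). It vanishes for $s\ge d$, since flags with $H_0=0$ contribute nothing to $\mathcal G_d(r)$.

*(2)* Even differentials vanish by parity. On $Q_{-1-2m}R_\bullet$, the operation $\psi^\lambda$ is a $\Gamma^{(-m)}$-linear chain map lifting the identity of $A$. It is therefore homotopic to the identity. Because of the factor $u^e$ in (3), $\psi^\lambda$ acts on $E^2_{s,2r+1}$ by $\lambda^{m-r}$. The differential $d^{2a+1}$ commutes with $\psi^\lambda$ and lowers $r$ by $a$.

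*(3)* The bar resolution of $\mathrm{triv}(X)$ is a pointed functor of $X$. Assembly therefore gives a simplicial map $B^2R_\bullet(T_{m+1})\to R_\bullet(T_m)$, which is an equivalence in weight 1. On (4) it induces change of rings along $\Gamma^{(-m-1)}\subset\Gamma^{(-m)}$. Dually, this is the map induced by the inclusions

$$c(H_s)^{-m}c(H_0)^r\mathcal F\subset c(H_s)^{-m-1}c(H_0)^{r+1}\mathcal F.$$

That map is $\tau$. ∎

## 5. A finite length theorem

The module $C^i$ is finite over $\mathcal O_i$ and free via $\alpha$. It therefore has depth $h$, so it is also free via $\beta$. Using $\beta$, define a complex of finite free $A$-modules

$$\mathcal C(r)=(C^0\to\dots\to C^h),\qquad\partial_rx=c_1^r\otimes x.$$

Multiplication by $c_i$ on $C^i$ is a chain map $\tau:\mathcal C(r)\to\mathcal C(r+1)$.

**Proposition 5.1.** *For $r\ge0$, the only cohomology of $\mathcal C(r)$ is $N_r=H^h\mathcal C(r)$, and it has length $\binom rh$. The map $\tau^e:N_r\to N_{r+e}$ is injective with image $p^eN_{r+e}$.*

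*Proof. Step 1: level structures.* Let $V=\mathbb F_p^h$. Let $\mathcal R$ be the ring of Drinfeld level structures $v\mapsto x_v$ from $V$ to the universal deformation $G$. It is regular local, and its associated graded ring is $S=\mathrm{Sym}_{\mathbb F_p}V$, with $x_v$ having leading form $v$ [Dr].

A subspace $U\subset V$ gives an isogeny $\phi_U:G\to G/U$, and $\phi_V=[p]$. The element $\phi_U(x_v)$ has leading form $f_U(v)=\prod_{y\in U}(v-y)$. The element $c(U)=\phi_U'(0)$ has leading form $\bar c(U)=\prod_{0\ne y\in U}y$.

Take a flag $U_0\subsetneq\dots\subsetneq U_s=V$, with dimensions $a_0<\dots<a_s$ and stabiliser $W\subset GL(V)$. Put $U_{-1}=0$ and $a_{-1}=0$. By [KM], $S^W$ is polynomial on the Dickson invariants of the spaces $f_{U_{l-1}}(U_l)$. These generators have degrees

$$p^{a_l}-p^b,\qquad 0\le l\le s,\quad a_{l-1}\le b<a_l.\tag{5}$$

They are the leading forms of coefficients of the Weierstrass polynomials of the isogenies $G/U_{l-1}\to G/U_l$. These coefficients are $W$-invariant. Hence $\mathrm{gr}(\mathcal R^W)=S^W$, and these coefficients topologically generate $\mathcal R^W$.

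The chain $G/U_0\to\dots\to G/U_s=G$ is classified by a $\beta$-linear map

$$\mathcal O_{a_1-a_0}\otimes\dots\otimes\mathcal O_{a_s-a_{s-1}}\to\mathcal R^W.\tag{6}$$

This map is onto. Its image $\mathcal R'$ contains the coefficients of every isogeny in the chain, so we need only check $\phi_{U_0}$. Let $\theta:G/U_0\to G$ be the composite. Then $\phi_{U_0}\circ\theta=[p]$ has coefficients in $\mathcal R'$. Over both $\mathcal R'$ and $\mathcal R$, power series in $X$ form a free module over power series in $\theta(X)$, with basis $1,X,\dots,X^{\deg\theta-1}$. Uniqueness of the expansion of $[p]$ gives $\phi_{U_0}\in\mathcal R'[[X]]$.

Now suppose $a_l=h-s+l$ for all $l$. Then (6) induces a surjection

$$C^s\to\mathcal R^W\Big/\sum\mathcal R^{W'},\tag{7}$$

where $W'$ runs over the stabilisers of the flags omitting one $U_l$ with $0<l<s$.

We claim (7) is bijective. Since $C^s$ is torsion free, we may invert $p$. Then $\mathcal O_1^{\otimes s}$ is reduced, and its geometric points are maximal flags in subgroups $H$ of order $p^s$. The condition $pH=0$ is open and closed.

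* Where $pH\ne0$, the poset of proper nonzero subgroups of $H$ is contractible, through $H'\supset H'[p]\subset H[p]$. So $C^s$, its top reduced cohomology, vanishes there.
* Where $pH=0$, every geometric point comes from a level structure on the target. So (6) is bijective there.

This proves the claim. In particular, $c_h$ acts on $C^h$ as $p$.

*Step 2: the building.* Let $\mathcal L(r)^s$ be the group of $GL(V)$-equivariant functions $f$ on flags $U_0\subsetneq\dots\subsetneq U_s=V$ with $f(U_\bullet)\in c(U_0)^r\mathcal R$. The differential is the alternating sum of the deletions of subspaces other than $V$.

Filter this complex by $\dim U_0$. For $U_0\neq V$, the graded piece consists of equivariant reduced cochains on the Tits building of $V/U_0$. Over $\mathbb Z_p$, the reduced chain complex of a building is equivariantly homotopy equivalent to its Steinberg module in top degree [We]. So each graded piece has cohomology only in top degree, where it is $c(U_0)^r$ times the module (7).

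Since $c(U_1)=c_1\,c(U_0)$ when $U_1/U_0$ has dimension one, the induced differential is $\partial_r$. Thus $H^*\mathcal L(r)\cong H^*\mathcal C(r)$.

*Step 3: finiteness.* Filter $\mathcal L(r)$ by powers of the maximal ideal of $\mathcal R$. By Step 1, $\mathrm{gr}\,\mathcal L(r)$ is the same construction with $\bar c(U_0)^rS$ in place of $c(U_0)^r\mathcal R$. It is a complex of finite $S^{GL(V)}$-modules. We show that its cohomology is supported at the origin.

Extend scalars to $\overline{\mathbb F}_p$. Let $\xi:V\to\overline{\mathbb F}_p$ be a nonzero point of $\operatorname{Spec}S$, with kernel $V_0\ne V$. Completing at the image of $\xi$ replaces $S$ by its completion $\hat S$ at $\xi$, and replaces $GL(V)$ by the stabiliser of $\xi$.

Put $\rho U=U\cap V_0$. Then $\bar c(U)\hat S=\bar c(\rho U)\hat S$. Extend cochains by zero to degenerate flags and to flags not ending in $V$. The prism operator

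$$(\kappa f)(U_0,\dots,U_s)=\sum_i(-1)^if(\rho U_0,\dots,\rho U_i,U_i,\dots,U_s)$$

respects the coefficient condition and equivariance. It is a homotopy between the identity and $\rho^*$. But $\rho^*=0$, since $\rho V\ne V$. So the completed complex is acyclic.

Therefore $\mathrm{gr}\,\mathcal L(r)$ has finite cohomology. By completeness so does $\mathcal L(r)$, with the same alternating sum of lengths.

The acyclicity lemma [PS] says that a complex of finite modules of depth $\ge l$, of length $l$ and with finite length cohomology, has cohomology only at its last term. So $\mathcal C(r)$ has cohomology only in degree $h$.

*Step 4: the length.* Put $z_b=z^{p^b}$. By (5), the alternating sum of the Hilbert series of $\mathrm{gr}\,\mathcal L(r)$ is

$$\chi(z)=z_0^{-r}\,z_0\cdots z_{h-1}\sum_{a=0}^h\frac{z_a^r\,y_a}{\prod_{b<a}(z_b-z_a)},$$

where

$$y_a=\sum_{a=a_0<\dots<a_s=h}(-1)^s\prod_{l=1}^s\ \prod_{a_{l-1}\le b<a_l}\frac1{z_b-z_{a_l}}.$$

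The $y_a$ are determined by $y_h=1$ and by $\sum_{a'\ge a}y_{a'}\prod_{a\le b<a'}(z_b-z_{a'})^{-1}=0$ for $a<h$. By Lagrange interpolation, $y_a=\prod_{b>a}(z_b-z_a)^{-1}$ solves this recursion. Applying Lagrange interpolation again,

$$\chi(z)=(-1)^h\,z_0^{-r}\,z_0\cdots z_{h-1}\ \mathsf h_{r-h}(z_0,\dots,z_h).$$

Here $\mathsf h_i$ is the complete symmetric polynomial, which is zero for $i<0$. Setting $z=1$ gives $\operatorname{length}N_r=\binom rh$.

*Step 5: the map $\tau$.* The chain map $\tau^e$ is injective. Its cokernel has terms $C^i/c_i^e$ for $1\le i\le h$, each of depth $h-1$, and it has finite length cohomology. By the acyclicity lemma, the cokernel has cohomology only in degree $h$. So $N_r\to N_{r+e}$ is injective. Its image is $p^eN_{r+e}$, because $c_h=p$ on $C^h$. ∎

## 6. Large weights

**Proposition 6.1.** *Fix $r,e\ge0$. For all sufficiently large $d$ and all $0\le s\le h$,*

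$$\operatorname{length}H^s\mathcal G_d(r)=\binom hs\binom{r+h-s}{h},$$

*and $\tau^e:H^s\mathcal G_d(r)\to H^s\mathcal G_d(r+e)$ is injective with image $p^eH^s\mathcal G_d(r+e)$.*

By §2.1, $\beta$ induces an isomorphism $A/I_d\cong\bar{\mathcal O}_d/c_d$ for an ideal $I_d$ of finite colength. This ideal cuts out the locus where $\Phi^d$ lifts to a homomorphism $f_d:Y\to G$ with derivative zero. By (P3), $\mathcal G_d(r)$ is quasi-isomorphic, compatibly with $\tau$, to the quotient of $\mathcal C(r)$ with terms

$$\mathcal K_d(r)^i=C^i/\alpha(I_{d-i})C^i.\tag{8}$$

Here $I_d=A$ for $d\le0$.

**Lemma 6.2.** *The ideals $I_d$ tend to zero $\mathfrak m$-adically. For $d\ge1$, the ideal $I_d$ is generated by a regular sequence $g_d\in A^h$. For $d\ge2$, these sequences satisfy*

$$\beta(g_d)=\Theta_d\,\alpha(g_{d-1})$$

*for a matrix $\Theta_d$ over $\mathcal O_1$ with $\Theta_d\equiv c_1\cdot\mathrm{Id}$ modulo $\alpha(I_{d-1})$.*

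*Proof.* Over $A/\mathfrak m^N$, a fixed power of $p$ times any endomorphism of $G_0$ lifts to a homomorphism $Y\to G$ [Ka, Lemma 1.1.3]. A further fixed power of $p$ kills the derivative. Since $\Phi^h=[p]$, we get $I_d\subset\mathfrak m^N$ for large $d$.

For a finite $\mathbb Z_p$-module $M$, let $\mathrm{Ob}(M)$ be the group of symmetric 2-cocycles on $Y$ with values in $M$, modulo coboundaries of series in $x^2M[[x]]$. Apply the Lubin–Tate theorem to the square-zero extension $\mathbb Z_p\oplus M$. It gives fixed cocycles $\eta_1,\dots,\eta_{h-1}$ over $\mathbb Z_p$ such that every cocycle is uniquely $\sum m_i\eta_i$ plus the coboundary of a series in $xM[[x]]$. Recording also the linear coefficient of that series gives a natural isomorphism $\mathrm{Ob}(M)\cong M^h$.

Suppose $f:Y\to G$ has derivative zero and is defined modulo a finite square-zero ideal $M$. Lift it to a series $\tilde f$ with no constant or linear term. The cocycle

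$$\tilde f(x+_Yy)-_G\tilde f(x)-_G\tilde f(y)$$

defines a class $o(f)\in M^h$. This class vanishes exactly when $f$ lifts to a homomorphism with derivative zero. It is compatible with base change, and $o(\phi\circ f)=\phi'(0)\,o(f)$ for any homomorphism $\phi$ defined over the whole ring.

Let $g_d\in A^h$ lift $o(f_d)\in(I_d/I_d^2)^h$. Then $f_d$ lifts over $A/(I_d^2,g_d)$. The universal property of $I_d$ gives $I_d=(I_d^2,g_d)$, so $I_d=(g_d)$ by Nakayama's lemma. As $I_d$ is $\mathfrak m$-primary and $A$ is regular of dimension $h$, the sequence is regular.

Finally, let $J=\alpha(I_{d-1})\mathcal O_1$, and let $\phi$ be the universal isogeny over $\mathcal O_1$. Modulo $J$, the composite $\phi\circ\alpha(f_{d-1})$ lifts $\Phi^d$ and has derivative zero. So $\beta(I_d)\subset J$, and this composite is $\beta(f_d)$. Comparing obstruction classes gives $\beta(g_d)\equiv c_1\alpha(g_{d-1})$ modulo $J^2$, as required. ∎

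The next lemma is a form of Eisenbud's adic approximation theorem [Ei].

**Lemma 6.3.** *Let $(F,\delta)$ be a bounded complex of finite free $A$-modules with finite length cohomology. There is an $N$ with the following property. For every differential $\delta'\equiv\delta$ modulo $\mathfrak m^{2N}$, the group $H^*(F,\delta')$ maps isomorphically onto the image of*

$$H^*(F/\mathfrak m^{2N})\to H^*(F/\mathfrak m^N).$$

*Proof.* By Artin–Rees, the spectral sequence of the $\mathfrak m$-adic filtration of $(F,\delta)$ converges and degenerates at a finite page. Choose $N$ so that $E_N=E_\infty$ and this page lies in filtrations $<N$.

The spectral sequence for $\delta'$ has the same $E_N$-page, and there is no room for further differentials. So no nonzero $\delta'$-cohomology class has filtration $\ge N$, which gives injectivity. Also, any $x$ with $\delta'x\in\mathfrak m^{2N}F$ agrees with a cycle modulo $\mathfrak m^N$, as one sees by subtracting cycles one filtration at a time. This identifies the image. ∎

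*Proof of Proposition 6.1.* Let $d>h$. The Koszul complex of $\alpha(g_{d-i})$ on $C^i$ resolves $\mathcal K_d(r)^i$ by modules that are free via $\beta$. The maps $c_1^r\Lambda^b\Theta_{d-i}$ lift $\partial_r$ to these resolutions.

Wall's construction [Wa] now gives a free complex quasi-isomorphic to $\mathcal K_d(r)$:

$$F=\bigoplus_{0\le i,b\le h}\Lambda^b(\mathbb Z_p^h)\otimes C^i,\qquad\deg=i-b,\qquad\delta=\sum_{k\ge0}\delta_k.$$

Here $\delta_k$ changes $(i,b)$ by $(k,k-1)$. Up to sign, $\delta_0$ is the Koszul differential, and $\delta_1$ is the chosen lift. The higher $\delta_k$ are successive null-homotopies, which exist because negative Ext groups vanish.

Do the same for $r+e$. In the same way, $\tau^e$ lifts to a chain map $\sum\tau_k$, where $\tau_0=c_i^e$ and $\tau_k$ changes $(i,b)$ by $(k,k)$.

The module $F$ does not depend on $d$, and $A$ is compact. So every infinite set of values of $d$ contains a sequence along which both differentials and the chain map converge. It suffices to prove the proposition for large $d$ in such a sequence.

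By Lemma 6.2, the limit has $\delta_0=0$, and $\delta_1=1\otimes\partial_{r+b}$ in exterior degree $b$. Filter the limit complex by $b$. By Proposition 5.1, the $b$th graded piece has cohomology $\Lambda^b\otimes N_{r+b}$, in degree $h-b$. Any further differential would raise both $b$ and the degree, so there is none. Hence the limit complex has

$$H^s=\Lambda^{h-s}(\mathbb Z_p^h)\otimes N_{r+h-s},$$

and the limit chain map induces $1\otimes\tau^e$.

Both assertions therefore hold in the limit, by Proposition 5.1. Lemma 6.3 identifies these groups and this map with those for all large $d$ in the sequence. ∎

## 7. Proofs of the main results

Fix $n\ge3$. By (K), $K_*\Omega^nS^{2m+1}$ is dual to the Hopf algebra $K_*B^nT_m$, which does not depend on $m$. Define

$$\ell_j=\operatorname{length}\mathbb D^n_{p^j}(T_m).$$

By Proposition 4.1(1), $\mathbb D^n_w(T_m)=0$ when $w$ is not a power of $p$.

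**The form of the series.** Let $o(w)$ be the number of exterior generators of weight $w$. The series is the product of (2) and $\prod_w(1+\epsilon t^w)^{o(w)}$.

Setting $\epsilon=-1$ gives the Euler characteristics of the Snaith summands. These are finite spectra, so their Euler characteristics can be computed rationally. Rationally, $\Omega^nS^{2m+1}$ has free graded commutative homology on one generator of weight 1. So the series at $\epsilon=-1$ is $(1-t)^{\pm1}$.

Compare exponents of $1-t^w$ for $w>1$. We find $o(p^j)=\ell_j-\ell_{j-1}$, and $o(w)=0$ for all other $w>1$. Weight 1 has a single class, of the parity of $n-1$. This proves the product formula in Theorem A, and shows that the $\ell_j$ are nondecreasing.

**Proof of Theorem B.** The inequality follows from Proposition 4.1(1). By Proposition 4.1(2), $d^{2a+1}$ vanishes unless $p-1$ divides $a$. So the first possible differential is $d^{2p-1}$. There is no room for it if $\min(h,j)\le2p-2$.

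For arbitrary odd $p$, we prove the following by induction on $k\geq 2$: *for each $m$ and each total degree $n'\ge2$, the differential $d^k$ vanishes in that degree for all large $j$.* Only $k=2a+1\le h$ needs attention. Taking $\lambda=1+p$ in Proposition 4.1(2) shows that $p^hd^k=0$.

Iterating Proposition 4.1(3) gives a map

$$\pi:E_{s,q+2h}(T_{m+h})\to E_{s,q}(T_m).$$

For large $j$, the inductive hypothesis gives $E^k=E^2$ in the finitely many degrees involved. By the Pontryagin dual of Proposition 6.1, for large $j$ the map $\pi$ is surjective in these degrees and kills every element annihilated by $p^h$. So any $x$ of total degree $n'$ can be written $\pi\tilde x$, and

$$d^kx=\pi(d^k\tilde x)=0.$$

This completes the induction and gives equality for large $j$. ∎

**Proof of Theorem A.** By Theorem B and Proposition 6.1, for large $j$,

$$\ell_j=\sum_{2r+1-s=n}\binom hs\binom{r+h-s}h=[z^{n-1}]\frac{(1+z)^h}{(1-z^2)^{h+1}}=[z^{n-1}]\frac1{(1-z)^h(1-z^2)}=L(n).$$

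In particular, there are finitely many exterior generators.

For even spheres we use a graded form of Serre's splitting. By (K), it suffices to treat $T'=\mathrm{triv}(S^0)$.

The weight 2 topological André–Quillen homology of any $R\in\mathcal A$ is the cofibre of $\mathrm{Sym}^2R(1)\to R(2)$. For $T'$ this is $S^1$. So we get a map $T'\to T''$, where $T''$ is the trivial algebra on $S^1$ in weight 2. The map $BT'\to BT''$ is an equivalence on weight 2 André–Quillen homology. Since $\mathrm{Sym}^2S^1=0$, it is an equivalence in weight 2.

Combine this map with the truncation $BT'\to\mathrm{triv}(S^1)$, using the cogroup structure. We obtain

$$BT'\to\mathrm{triv}(S^1)\otimes BT''.$$

On dual $K$-homology this is the multiplication map $\langle1,x\rangle\otimes\mathbb F_p[x^2]\to\mathbb F_p\langle x\rangle$ into the tensor algebra on $x$, which is bijective. So the map is an equivalence. Applying $B^{n-1}$ gives the series $\Pi_{n-1}(t)\Pi_n(t^2)$. ∎

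**Proof of Corollary C.** Apply (K) with $k=n$, and set $\epsilon=1$. The generating function is $\Pi_n(t)$ for $n$ odd and $\Pi_{n-1}(t)\Pi_n(t^2)$ for $n$ even. It is rational, with poles only at roots of unity.

The pole at $1$ has order $L(n)$ in the first case and $L(n-1)+L(n)=\binom{n+h-1}h$ in the second. Every other pole has smaller order, because of the factor $1/(1-t)$. Partial fractions give the asymptotic formula. ∎

### Comparison with the known cases

* At height 1, the complex (8) for $d=j+1$ is $p^r:\mathbb Z/p^{j+1}\to\mathbb Z/p^j$. So $\ell_j-\ell_{j-1}$ is 1 for $1\le j\le\lfloor n/2\rfloor$, and 0 afterwards.
* In weight $p$, put $N=(p^h-1)/(p-1)$. Then (8) maps $A/I_2$, of length $N+1$, onto the ideal $(c_1^r)$ of $\mathbb F_p[c_1]/c_1^N$. So $\ell_1-\ell_0=\min(\lfloor n/2\rfloor,N)$, in agreement with [BHK].
* The formula for $L$ gives $L(2)=h$, in agreement with [Ya].
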